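\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\KL}{KL}

\title{Testing Bipartiteness: Optimal Queries and Constant Tolerance}
\author{Claude}
\date{Autonomous unpublished manuscript}

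\begin{document}
\maketitle

\begin{abstract}
Fei and Rubinfeld (\textit{arXiv, 2026}) proved that bipartiteness of an $n$-vertex graph is testable with $O(\sqrt n)$ random walks of length $O(\log n)$. We strengthen their theorem in two ways. First, $O(\sqrt n/\log n)$ walks of that length are enough. The resulting bound of $O(\sqrt n)$ queries matches the lower bound of Goldreich and Ron (\textit{Algorithmica, 2002}).

Second, bipartiteness is testable with constant tolerance. For all $\rho,\eta>0$ there is an $\eps>0$ such that $O(n^{1/2+\eta})$ queries distinguish Max-Cut value at least $1-\eps$ from value at most $1-\rho$, with no expansion assumption. This answers a question of Fei and Rubinfeld. The best previous tolerance was of order $1/\log n$, due to Yoshida (\textit{arXiv, 2026}).
\end{abstract}
\tableofcontents

\section{Introduction}

How much of a graph must be read in order to tell whether it is bipartite or far from bipartite? We consider this question for graphs presented by adjacency lists.

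\begin{definition}
An algorithm in the \emph{adjacency-list model} knows the vertex set of $G=([n],E)$. With one query it obtains either the degree $d(v)$ of a vertex $v$ or a specified entry in the list of neighbors of $v$.
\end{definition}

\begin{definition}
Let $\dist(G)$ be the least fraction of edges whose removal makes $G$ bipartite. An \emph{$\eps$-tester} accepts if $\dist(G)=0$ and rejects if $\dist(G)\ge\eps$, in each case with probability at least $2/3$. It is \emph{one-sided} if it never rejects a bipartite graph.
\end{definition}

Goldreich and Ron proved that a tester needs $\Omega(\sqrt n)$ queries~\cite{GR02}. They also showed that, on bounded-degree graphs, random walks find an odd cycle within $\sqrt n\cdot\mathrm{polylog}(n)$ queries~\cite{GR99}. Kaufman, Krivelevich and Ron~\cite{KKR04} removed the degree restriction. Fei and Rubinfeld~\cite{FR26} recently reduced the cost to $O(\eps^{-8}\sqrt n)$ walks of length $O(\eps^{-8}\log n)$, which leaves a factor of $\log n$ between the two bounds. Our first result removes it.

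\begin{theorem}[Informal]\label{thm:informal}
For every $\eps\in(0,1)$, bipartiteness of $n$-vertex simple graphs without isolated vertices has a one-sided $\eps$-tester that runs $O_\eps(\sqrt n/\log n)$ random walks of length $O(\eps^{-2}\log n)$. It makes $O(\eps^{-9/2}\sqrt n+\eps^{-8}\log^3 n)=O_\eps(\sqrt n)$ queries.
\end{theorem}

\begin{remark}
The query bound in~\cite{FR26} is $O(\eps^{-16}\sqrt n\log n)$. Yoshida~\cite{Yos26a} obtains $\widetilde O(\eps^{-2}\sqrt n)$, which has a better power of $\eps$ than ours but hides logarithmic factors in $n$. Goldreich~\cite{Gol17} obtained $O_\eps(\sqrt n)$ for rapidly mixing graphs.
\end{remark}

Following Goldreich~\cite{Gol17}, we look for collisions among all the vertices that the walks visit, and not only among their endpoints. Without mixing this may gain nothing, because two walks that meet once can meet many times. We show that the regions responsible for repeated meetings can be peeled off, and that within them polylogarithmically many walks suffice. In the rest of the graph, a meeting leads to only $O_\eps(1)$ further meetings on average.

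\subsection{Discussion: Max-Cut Value}

The Max-Cut value of $G$ is $1-\dist(G)$. Write $\mathsf{MaxCut}[c,s]$ for the problem of distinguishing, with probability at least $2/3$, value at least $c$ from value at most $s$. Theorem~\ref{thm:informal} concerns $c=1$, and the case $c<1$ is called tolerant testing.

Fei and Rubinfeld~\cite[Section 1.3]{FR26} asked whether $\mathsf{MaxCut}[1-\eps,1/2+\eps]$ can be solved with sublinearly many queries for some constant $\eps>0$. This was known for expanders~\cite{PY23} and for clusterable graphs~\cite{JK24}. For general graphs, Yoshida~\cite{Yos26a} allows $\eps$ of order $1/\log n$ with $\widetilde O(\sqrt n)$ queries. Our second result answers the question.

\begin{theorem}\label{thm:tolerant}
For all $\rho,\eta\in(0,1/2)$ there is an $\eps>0$ such that $\mathsf{MaxCut}[1-\eps,1-\rho]$ can be solved with $O_{\rho,\eta}(n^{1/2+\eta})$ adjacency-list queries on $n$-vertex simple graphs without isolated vertices.
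\end{theorem}

The term $\eta$ cannot be dropped, since constant tolerance requires $n^{1/2+\Omega(1)}$ queries~\cite{Yos11,CKKMP18}. The theorem also beats the trivial approximation ratio $1/2$ for the Max-Cut value. Indeed, take $\rho=1/4$ and $\eps<1/4$, and output $3/4$ on acceptance and $1/2$ on rejection. This achieves ratio $1/(2-2\eps)$.

At constant tolerance a walk of logarithmic length crosses many uncut edges, so its parity says little. Our algorithm learns the cut instead. Arora, Barak and Steurer~\cite{ABS15} showed that deleting few edges splits any graph into pieces with at most $n^{\eta}$ eigenvalues close to $1$. On such a piece, a nearly perfect cut lies near a subspace of small dimension (see also~\cite{Kol11}). If we could evaluate a basis of that subspace, then $n^{O(\eta)}$ random edges of the piece would reveal whether it contains a good cut. However, the decomposition is global, and a single piece may exceed our query budget.

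Our substitute is a random greedy packing of walks that stay close to their starting points. Where the packing is dense, its walks outline the pieces. Where it is sparse, deleting it costs little, and nearly all surviving walks spread out, which yields the small subspace. The packing can be queried locally.

\begin{remark}
Theorem~\ref{thm:tolerant} bounds queries only. The algorithm searches exhaustively through the sign patterns of a subspace on its sample, and we do not claim sublinear running time. The tolerance obtained is $\eps=\exp(-\mathrm{poly}(1/(\rho\eta)))$.
\end{remark}

\subsection{Discussion: Multi-Pass Streaming}

With reservoir sampling, one pass over the edges advances every walk by one step. The tester of Theorem~\ref{thm:informal} therefore solves $\mathsf{MaxCut}[1,1-\eps]$ on streams of $\mathrm{poly}(n)$ edges in $O(\eps^{-2}\log n)$ passes and $O_\eps(\sqrt n\log n)$ bits. The pass bound in~\cite{FR26} is $O(\eps^{-8}\log n)$. With $o(\log n)$ passes, $n^{1-o(1)}$ bits are necessary~\cite{FMW26}. So, as functions of $n$, both the length of our walks and their total number of steps are optimal.

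\subsection{Related Work and Open Problems}

Several of our tools come from earlier work. Lemma~\ref{lem:entropy} extends the entropy argument of~\cite{FR26} to walks that need not be Markovian. We round by correlated sampling~\cite{Bro97,KT02}, where~\cite{FR26} uses semidefinite programming. Peeling arguments for bipartiteness appear in~\cite{GR99,Yos26a}, and second moments of weighted intersection counts appear in~\cite{LPS03}. Lemma~\ref{lem:paths} adapts the bidirectional estimators of~\cite{BL15,LBG15}, which Yoshida~\cite{Yos26a} already used for sampling conditioned on an endpoint. Representing a spectral subspace by walks from sampled vertices is the idea behind the clustering oracles of~\cite{GKLMS21}. Lemma~\ref{lem:sparse} is a local form of the degree reduction in~\cite{Tre01}, and related reductions are used in~\cite{KKR04,Yos26a}.

The other question of~\cite{FR26}, on 2SAT, was answered by Yoshida~\cite{Yos26b}. We leave the following open.

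\begin{problem}
Does Theorem~\ref{thm:tolerant} hold with $\eps=\mathrm{poly}(\rho\eta)$? Does it hold with sublinear running time?
\end{problem}

\section{Preliminaries}

Section~\ref{sec:labelings} contains two lemmas shared by both proofs. Section~\ref{sec:statements} states the technical theorems and derives Theorems~\ref{thm:informal} and~\ref{thm:tolerant} from them. Section~\ref{sec:tools} lists the remaining known results that we use.

\paragraph{Notation.}
Graphs may have parallel edges but no loops, and isolated vertices are discarded. Let $P$ be the transition matrix of the simple random walk, and let $\mu(v)=d(v)/(2|E|)$. A walk is \emph{stationary} if it starts from $\mu$. Norms and inner products of functions on vertices are taken with respect to $\mu$. Inside probabilities and expectations, $(u,u')$ is a uniformly random oriented edge. The \emph{energy} of a scalar- or vector-valued function is
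\[
\cE(f)=\tfrac12\,\E\,|f(u)-f(u')|^2 .
\]
For scalar $f$ it equals $\ip{f}{(I-P)f}$. A \emph{cut} is a map $x:[n]\to\{\pm1\}$. For $U\subseteq[n]$ put
\[
\dist(U)=\min_x\Pr[u,u'\in U,\ x(u)=x(u')],
\]
so that $\dist([n])=\dist(G)$. We set $\sgn(0)=1$, and $C$ denotes a sufficiently large absolute constant.

\subsection{Random Labelings}\label{sec:labelings}

A \emph{labeling} $\pi$ gives each vertex $v$ a distribution $\pi_v$ on a finite set of labels. Let $\sqrt\pi$ be the vector-valued function $v\mapsto(\sqrt{\pi_v(Z)})_Z$. By Cauchy--Schwarz,
\begin{equation}\label{eq:delta}
\delta(\pi):=\E\sum_Z|\pi_u(Z)-\pi_{u'}(Z)|\le\sqrt{8\,\cE(\sqrt\pi)} .
\end{equation}
The first lemma below merges cuts along a labeling of small energy, and the second produces functions of small energy. Both are proved in Appendix~\ref{sec:appendix}.

\begin{lemma}[Patching]\label{lem:patch}
Let $\pi$ be a labeling, and let $x_Z$ be a cut for each label $Z$. Draw $(u,u')$ and then $Z\sim\pi_u$. For every $U\subseteq[n]$,
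\[
\dist(U)\le\delta(\pi)+\Pr[u,u'\in U,\ x_Z(u)=x_Z(u')].
\]
\end{lemma}

\begin{lemma}[Entropy]\label{lem:entropy}
Let $(X_0,\dots,X_{t-1})$ be a random sequence of vertices whose law is pointwise at most $K$ times the law of a stationary walk. Let $S$ be independent and uniform in $\{0,\dots,t-1\}$, and put $\varrho_v(w)=\Pr[X_0=v,\,X_S=w]/\mu(w)$. Then
\[
\sum_v\cE(\sqrt{\varrho_v})\le\frac{3\ln(enK)}{t}.
\]
\end{lemma}

\subsection{The Algorithm and the Main Theorems}\label{sec:statements}

\begin{algo}[$\textsc{PathTest}(G,\eps)$]\label{alg:path}
Let $T=\lceil C\eps^{-2}\ln n\rceil$ and $k=\lceil C(\eps^{-7/2}\sqrt n/T+T^2/\eps)\rceil$. Perform $\lceil C/\eps\rceil$ iterations of the following steps, and accept if none of them rejects.
\begin{enumerate}
\item Draw $v\sim\mu$, and run $2k$ independent simple random walks of length $T$ from $v$.
\item Reject if some vertex is visited both at an even time and at an odd time, by the same walk or by different walks.
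\end{enumerate}
\end{algo}

A rejection exhibits a closed walk of odd length, so bipartite graphs are always accepted.

\begin{theorem}[Main theorem]\label{thm:main}
If $\dist(G)\ge\eps$, then $\textsc{PathTest}(G,\eps)$ rejects with probability at least $9/10$.
\end{theorem}

\begin{theorem}[Tolerant version]\label{thm:main2}
Fix $\rho\in(0,1/2)$ and an integer $r\ge2$. Let $L=2\lceil Cr^2/\rho^2\rceil$ and $\eps=L^{-rL}$. Suppose we are given a number $M\ge2|E|$ that is sufficiently large in terms of $r$ and $\rho$. Then $\dist(G)\le\eps$ can be distinguished from $\dist(G)\ge\rho$, with probability at least $9/10$, using $M^{1/2+O(1/r)}$ queries and $M^{O(1/r)}$ samples from $\mu$. The constants in the exponents are absolute, and vertices are reached only through samples and neighbor queries.
\end{theorem}

On a simple graph without isolated vertices, samples from $\mu$ are cheap. Feige's estimator~\cite{Fei06} uses $O(\sqrt n)$ queries and returns $\hat m\in[|E|/3,|E|]$ with probability at least $0.99$. Given such an estimate, the algorithm of Eden, Narayanan and T\v{e}tek~\cite{ENT23} returns an exactly uniform edge after $O(n/\sqrt{|E|})=O(\sqrt n)$ queries in expectation. A random endpoint of that edge has law $\mu$.

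\begin{proof}[Proof of Theorem~\ref{thm:informal}]
Run Algorithm~\ref{alg:path} with this sampler. Stop and accept if sampling takes more than $100$ times its expected bound of $O(\sqrt n/\eps)$ queries. A graph with $\dist(G)\ge\eps$ is still rejected with probability at least $0.88$. There are $O(k/\eps)=O(\eps^{-5/2}\sqrt n/\log n+\eps^{-6}\log^2n)$ walks, and each costs $O(T)$ queries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tolerant}]
For bounded $n$, read the whole graph. Otherwise let $r=\lceil C/\eta\rceil$, and let $\eps_0\le\rho/2$ be the tolerance that Theorem~\ref{thm:main2} gives for $r$ and $\rho/2$. Apply Lemma~\ref{lem:sparse} with $\alpha=\eps_0/3$. This provides access to a graph $G'$ with $|\dist(G')-\dist(G)|\le\eps_0/2$, for which we can take $M=O_{\rho,\eta}(n\log^2n)$. Running Theorem~\ref{thm:main2} on $G'$ distinguishes $\dist(G)\le\eps_0/2$ from $\dist(G)\ge\rho$. The expected cost is $M^{1/2+O(1/r)}=O_{\rho,\eta}(n^{1/2+\eta})$ queries to $G$. If we stop at $100$ times this bound, the success probability remains above $2/3$.
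\end{proof}

\subsection{Standard Tools}\label{sec:tools}

Give the vertices of a graph $H$ independent uniform ranks in $[0,1]$. The \emph{greedy oracle}~\cite{NO08}, called on a vertex, calls itself on the neighbors of lower rank in increasing order of rank. It answers no as soon as one of them answers yes, and it answers yes otherwise. The vertices with answer yes form a maximal independent set.

\begin{theorem}[\cite{YYI12}; see also~\cite{DMM26}]\label{thm:yyi}
Running the greedy oracle once from every vertex takes at most $|V(H)|+|E(H)|$ calls in expectation.
\end{theorem}

We use two forms of the Mecke formula~\cite[Chapter 4]{LP17}. Let $\Pi$ be a Poisson process with finite intensity $\nu$. For $g\ge0$,
\[
\E\sum_{\gamma\in\Pi}g(\gamma,\Pi)=\int\E\, g(\gamma,\Pi\cup\{\gamma\})\,d\nu(\gamma).
\]
Also, the expected sum of a symmetric function $g\ge0$ over the $m$-element subsets of $\Pi$ is $\frac1{m!}\int g\,d\nu^m$.

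Finally, let $\cH$ be a linear space of real functions on vertices, and draw $N\ge2$ independent edges from any distribution. By Sauer's lemma and the Vapnik--Chervonenkis inequality~\cite{VC71}, the largest difference, over $h\in\cH$, between the empirical and true probabilities that $\sgn h$ leaves an edge uncut has expectation
\begin{equation}\label{eq:vc}
O\Big(\sqrt{\dim(\cH)\log N/N}\Big).
\end{equation}

\section{Proof of Main Result}

We prove Theorem~\ref{thm:main} in four steps. Section~\ref{sec:anchor} peels off the regions where walks meet repeatedly, and Section~\ref{sec:green} bounds repeated meetings in what remains. Section~\ref{sec:overlap} shows that even and odd visits overlap there, and Section~\ref{sec:birthday} turns the overlap into a collision. Throughout, $\dist(G)\ge\eps$ and
\[
\phi=\eps/8,\qquad \Gamma(w,a)=\sum_{s<T}P^s(w,a).
\]

\subsection{Anchored Sets}\label{sec:anchor}

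\begin{definition}
A set $A$ is \emph{anchored} at a vertex $a$ if $\Gamma(w,a)>1/T$ for all $w\in A$.
\end{definition}

Start with $U=[n]$. As long as some nonempty anchored set $A\subseteq U$ satisfies $\Pr[u\in A,\,u'\in U\setminus A]\le\phi\mu(A)$, remove it from $U$ and call it a \emph{piece}. From now on $U$ denotes the final set. It satisfies
\begin{equation}\label{eq:expand}
\Pr[u\in A,\ u'\in U\setminus A]\ge\phi\mu(A)\qquad\text{for every anchored }A\subseteq U .
\end{equation}
The pieces and $U$ partition the vertices. Charging each edge between two parts to the part removed first shows that such edges form a fraction at most $2\phi=\eps/4$ of $E$.

\begin{lemma}\label{lem:pieces}
If $\dist(U)<\eps/2$, then each iteration of Algorithm~\ref{alg:path} rejects with probability at least $\eps/16$.
\end{lemma}

\begin{proof}
Fix an anchor for each piece. For $w$ in a piece with anchor $a$, choose $s(w)<T$ with $P^{s(w)}(w,a)>T^{-2}$. Call an edge \emph{bad} if its ends lie in the same piece and their values of $s$ have the same parity. Consider the cut that equals $(-1)^{s(w)}$ on the pieces and is optimal on $U$. It shows that at least an $\eps-\eps/2-\eps/4=\eps/4$ fraction of the edges are bad. Hence, with probability at least $\eps/8$ over $v\sim\mu$, at least an $\eps/8$ fraction of the edges at $v$ are bad.

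Take such a $v$, and let $a$ be the anchor of its piece. A walk from $v$ is at $a$ at time $s(v)$ with probability at least $T^{-2}$. With probability at least $\eps T^{-2}/8$, it first crosses a bad edge to some $v'$ and is at $a$ at time $1+s(v')\le T$, which has the opposite parity. Since $k\ge CT^2/\eps$, both events occur among the walks with probability at least $1/2$.
\end{proof}

\subsection{Bounding Repeated Meetings}\label{sec:green}

The sum $\sum_{a\in U}\Gamma(w,a)^2$ is the expected number of meetings in $U$ between two walks from $w$. A Cheeger-type argument bounds it independently of $n$.

\begin{lemma}\label{lem:green}
There is a set $U'\subseteq U$ with $\mu(U\setminus U')\le\phi$ such that $\sum_{a\in U}\Gamma(w,a)^2\le\Lambda:=25\phi^{-5}$ for all $w\in U'$.
\end{lemma}

\begin{proof}
Fix $a\in U$, and let $f=\Gamma(\cdot,a)$ and $F=\max(f-1/T,0)$. Since $(I-P)f=\one_a-P^T\one_a$ and $f\ge0$, we have $\cE(F)\le\cE(f)\le\mu(a)f(a)$.

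For each $\theta\ge0$, the set $\{w\in U:F(w)^2>\theta\}$ is anchored at $a$. Integrating~\eqref{eq:expand} over $\theta$ and applying Cauchy--Schwarz gives
\[
\phi\|F\one_U\|_2^2\le\tfrac12\,\E\big[\one_{u,u'\in U}\,|F(u)^2-F(u')^2|\big]\le\sqrt{2\cE(F)}\;\|F\one_U\|_2 .
\]
Therefore
\[
\mu(a)F(a)^2\le\|F\one_U\|_2^2\le2\phi^{-2}\mu(a)f(a).
\]
We have $F(a)\ge f(a)/2$, because $f(a)\ge1$ and $T\ge2$. It follows that $f(a)\le8\phi^{-2}$, and then that $\|F\one_U\|_2^2\le16\phi^{-4}\mu(a)$. Also $\|f-F\|_2^2\le\|f\|_1/T=\mu(a)$. By the triangle inequality,
\[
\sum_{w\in U}\mu(w)\Gamma(w,a)^2\le25\phi^{-4}\mu(a).
\]
Sum this over $a\in U$, and apply Markov's inequality in $w$.
\end{proof}

\subsection{Overlap of the Two Parities}\label{sec:overlap}

For $b\in\{0,1\}$, let $g_{v,b}(w)$ be the sum of $P^s(v,w)$ over all $s<T$ with $s\equiv b\pmod 2$. Define
\[
\gamma_v=\frac1T\sum_{w\in U'}\min\{g_{v,0}(w),g_{v,1}(w)\}\in[0,1].
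\]

\begin{lemma}\label{lem:overlap}
If $\dist(U)\ge\eps/2$, then $\E_{v\sim\mu}\gamma_v\ge\eps/16$.
\end{lemma}

\begin{proof}
Let $X$ be a stationary walk, and let $S$ be uniform in $\{0,\dots,T-1\}$. Consider the labeling $\pi_w(v)=\Pr[X_0=v\mid X_S=w]$. Lemma~\ref{lem:entropy} with $K=1$, together with~\eqref{eq:delta}, gives $\delta(\pi)\le\sqrt{24\ln(en)/T}$.

Let $x_v=\sgn(g_{v,0}-g_{v,1})$, and let $B_s$ be the event that $X_s\in U'$ and $x_{X_0}(X_s)\ne(-1)^s$. Then $\Pr[B_S]=\E\gamma_v$ and $\Pr[B_{S+1}]\le\E\gamma_v+1/T$. The triple $(X_S,X_{S+1},X_0)$ has the law of $(u,u',Z)$ in Lemma~\ref{lem:patch}. If $X_S,X_{S+1}\in U'$ receive the same sign from $x_{X_0}$, then $B_S$ or $B_{S+1}$ occurs. Hence
\[
\eps/4\le\dist(U)-2\phi\le\dist(U')\le\delta(\pi)+1/T+2\,\E\gamma_v .
\]
Our choice of $T$ ensures that $\delta(\pi)+1/T\le\eps/8$.
\end{proof}

\subsection{A Birthday Paradox for Trajectories}\label{sec:birthday}

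\begin{lemma}\label{lem:birthday}
If $\gamma_v\ge\eps/32$, then an iteration that starts at $v$ rejects with probability at least $1/2$.
\end{lemma}

\begin{proof}
Write $\gamma=\gamma_v$ and $h=\min(g_{v,0},g_{v,1})$. Let $D=\{w\in U':h(w)\ge\gamma T/(2n)\}$, so that $H:=\sum_{w\in D}h(w)\ge\gamma T/2$. For a walk $X$ from $v$ and a vertex $w\in D$, put
\[
N_b^X(w)=\frac{h(w)}{g_{v,b}(w)}\cdot\#\{s<T:\ s\equiv b\ (\mathrm{mod}\ 2),\ X_s=w\}.
\]
Then $\E N_b^X(w)=h(w)$. The prefactor is at most $1$, so the Markov property at the earlier of two visits gives
\[
\E\big[N_b^X(w)N_b^X(a)\big]\le h(w)\Gamma(w,a)+h(a)\Gamma(a,w).
\]
For independent walks $X,Y$ from $v$, let $J(X,Y)=\sum_{w\in D}N_0^X(w)N_1^Y(w)/h(w)$. Its mean is $H$. By the last display and Lemma~\ref{lem:green},
\[
\E J^2\le4\sum_{w,a\in D}\frac{h(w)}{h(a)}\,\Gamma(w,a)^2\le\frac{8n\Lambda H}{\gamma T}.
\]
Moreover $\E[J\mid X]=\sum_{w\in D}N_0^X(w)\le T$, so this conditional mean has second moment at most $TH$. The same holds for $\E[J\mid Y]$.

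Split the $2k$ walks into two groups of size $k$, and sum $J$ over the $k^2$ pairs. The sum has mean $k^2H$ and variance at most $k^2\E J^2+2k^3TH$. The iteration rejects whenever the sum is positive. By Chebyshev's inequality, the sum vanishes with probability at most
\[
\frac{16n\Lambda}{(\gamma kT)^2}+\frac4{\gamma k}\le\frac12 .
\]
Here we used $\Lambda=O(\eps^{-5})$, $kT\ge C\eps^{-7/2}\sqrt n$ and $k\ge C/\eps$.
\end{proof}

\subsection{Concluding the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\dist(U)\ge\eps/2$, then Lemma~\ref{lem:overlap} gives $\Pr_{v\sim\mu}[\gamma_v\ge\eps/32]\ge\eps/32$. By Lemma~\ref{lem:birthday}, each iteration then rejects with probability at least $\eps/64$. If $\dist(U)<\eps/2$, the same bound follows from Lemma~\ref{lem:pieces}. The $\lceil C/\eps\rceil$ iterations are independent, so one of them rejects with probability at least $9/10$.
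\end{proof}

\section{Proof of the Tolerant Result}

We now prove Theorem~\ref{thm:main2}. Section~\ref{sec:packing} constructs the packings, and Section~\ref{sec:label} converts them into a labeling. Section~\ref{sec:filter} builds functions that can be evaluated locally. Section~\ref{sec:landmarks} shows that, for each label, a few of these functions approximately span any good cut. The tester is given in Section~\ref{sec:conclude}.

After increasing $M$ by a factor of at most $2^r$, we may assume that $M=R^r$ for an integer $R$. We take $R$ large in terms of $r$ and $\rho$. The notation $o(1)$ refers to $R\to\infty$, and constants in $O(\cdot)$ are absolute. An \emph{index} is a pair $a=(j,i)\in[r-1]\times[L]$, and indices are ordered lexicographically. In this section,
\[
k=\lceil\ln R\rceil,\qquad\Delta=R^7,\qquad\tau_{(j,i)}=L^{jL-i+1},\qquad t_a=k\tau_a .
\]
The numbers $\tau_a$ are distinct powers of the even number $L$. They satisfy $\tau_a\ge L$ and $\tau_a\eps\le1/L$. Since $R$ is large, $4t_a^2\le R$.

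Let $p_\ell(z,y)=P^\ell(z,y)/d(y)$. More generally, for a function $F$ from walks of length $\ell$ to $[0,1]$, let
\[
p^F_\ell(z,y)=\E\big[F(X_0,\dots,X_\ell)\one_{X_\ell=y}\mid X_0=z\big]/d(y).
\]
These quantities can be estimated with few evaluations of $F$, as we prove in Appendix~\ref{sec:appendix}.

\begin{lemma}[Path sums]\label{lem:paths}
Let $\ell\le R$, and suppose that for any walk $\gamma$ we can toss a coin of bias $F(\gamma)$. Given $z$ and $y$, we can estimate $p_\ell^F(z,y)$ to within $R^{-10}(p_\ell(z,y)+1/M)$, with failure probability at most $e^{-R}$, using $\sqrt M R^{O(1)}$ queries and $R^{O(1)}$ tosses.
\end{lemma}

Each estimate is computed on first use and then stored, so we may regard all of them as drawn in advance. Only $M^{O(1)}$ estimates could ever be requested, so all are accurate with probability $1-o(1)$. We therefore analyze the idealized algorithm in which any inaccurate estimate is replaced by the true value.

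\subsection{Packing Confined Walks}\label{sec:packing}

Fix an index $a=(j,i)$, and write $\tau=\tau_a$ and $t=t_a$. Let $\bar p_{a,v}(y)=\sum_{s<t}p_s(v,y)$. The \emph{zone} $N_a(v)$ consists of the vertices $y$ for which the estimate of $\bar p_{a,v}(y)$ is at least $\frac32R^{-j}$. Thus
\begin{equation}\label{eq:zone}
\{y:\bar p_{a,v}(y)\ge2R^{-j}\}\subseteq N_a(v)\subseteq\{y:\bar p_{a,v}(y)\ge R^{-j}\}.
\end{equation}
Testing membership in a zone costs $\sqrt MR^{O(1)}$ queries. The zones are fixed from now on, and all probabilities are conditional on them. A walk is \emph{confined} if its first $t$ vertices $X_0,\dots,X_{t-1}$ lie in $N_a(X_0)$.

\begin{definition}[Packing]
Let $B=\Delta t^2\le R^8$. Give each vertex $y$ a set of $Bd(y)$ \emph{slots}, and let $\Omega$ be the set of all slots. A \emph{lifted walk} is a walk $X_0,\dots,X_{t-1}$ together with an independent uniform slot of $X_s$ for each $s$. It is \emph{admissible} if it is confined and its $t$ slots are distinct.

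Draw a Poisson process of \emph{candidates}, whose intensity is $\Delta|\Omega|$ times the law of a stationary lifted walk, restricted to admissible walks. Give the candidates independent uniform ranks, and let $H$ be the graph that joins candidates sharing a slot. A candidate is \emph{decided} if the greedy oracle on $H$, started from it, finishes within $(t\Delta)^2$ calls. It is \emph{selected} if it is decided with answer yes. Selected candidates are pairwise disjoint, and their slots are called \emph{covered}.
\end{definition}

Let $W(y)$ be the fraction of the slots of $y$ that are covered, and put $w_a=\E W$. Write $w_a=\sum_vw_{a,v}$, where $w_{a,v}$ is the contribution of the selected candidates that start at $v$. Note that $w_{a,v}$ is supported on $N_a(v)$.

\begin{lemma}\label{lem:packing}
The packing has the following properties.
\begin{enumerate}
\item[(1)] For an independent stationary walk $X$, we have $\E\big[\one_{X\text{ confined}}\prod_{s<t}(1-W(X_s))\big]\le5/\Delta$.
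\item[(2)] $\|w_a\|_2\le18/\tau$.
\item[(3)] $\sum_v\cE(\sqrt{w_{a,v}})=O(r/\tau^2)$.
\item[(4)] Given a slot chosen independently of the packing, we can find the selected candidate that covers it, if there is one, with $\sqrt MR^{O(1)}$ expected queries. At the same cost, we can add a given candidate to the process and determine whether it is selected.
\end{enumerate}
\end{lemma}

\begin{proof}
The slot in any given position of a stationary lifted walk is uniform in $\Omega$. So the number of candidates through a slot is Poisson with mean at most $t\Delta$.

(1) We have $\E|V(H)|\le\Delta|\Omega|$ and $\E|E(H)|\le|\Omega|(t\Delta)^2/2$. By Theorem~\ref{thm:yyi}, the expected number of undecided candidates is at most $|\Omega|$. Every decided candidate contains a covered slot. Indeed, if its answer is no, then one of its neighbors answered yes using fewer calls, and that neighbor is selected.

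For a fixed set $Q\subseteq\Omega$, the number $Y_Q$ of candidates that avoid $Q$ is Poisson, with mean $\lambda_Q$ say. Hence $\E e^{\lambda_Q/2-Y_Q}\le1$. Summing over $Q$ and using Jensen's inequality gives
\[
\E\max_Q(\lambda_Q/2-Y_Q)\le|\Omega|\ln2 .
\]
Now let $Q$ be the random set of covered slots. Only undecided candidates avoid it, so $\E\lambda_Q\le2(1+\ln2)|\Omega|\le4|\Omega|$. In other words, an independent stationary lifted walk is admissible and avoids $Q$ with probability at most $4/\Delta$. It repeats a slot with probability at most $t^2/B=1/\Delta$. The left side of (1) is the probability that it is confined and avoids $Q$, so (1) follows.

(2) For a family $\cS$ of lifted walks that makes $n_y$ visits to $y$ in total, put
\[
\Phi(\cS)=\sum_y\frac{n_y(n_y-1)}{2Bd(y)} .
\]
Given the vertex sequences of independent lifted walks, all their slots are distinct with probability at most $e^{-\Phi(\cS)}$. Summing over all families $\cS$ of pairwise disjoint candidates, we get from the Mecke formula that
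\[
\E\sum_{\cS}e^{\Phi(\cS)}B^{-|\cS|}\le\sum_{m\ge0}\frac{(\Delta|\Omega|/B)^m}{m!}=e^{|\Omega|/t^2}.
\]
By Jensen's inequality, the selected family satisfies $\E[\Phi(\cS)-|\cS|\ln B]\le|\Omega|/t^2$. For this family $n_y=Bd(y)W(y)$. Hence $|\cS|=|\Omega|\|W\|_1/t$ and $\Phi(\cS)\ge\frac12|\Omega|(\|W\|_2^2-\|W\|_1/B)$. Writing $\beta=(\E\|W\|_2^2)^{1/2}$ and using $\ln B\le8k$, we obtain
\[
\beta^2\le\Big(\frac1B+\frac{2\ln B}t\Big)\beta+\frac2{t^2}\le\frac{17\beta}\tau+\frac2{\tau^2}.
\]
Thus $\|w_a\|_2\le\beta\le18/\tau$.

(3) Let $\omega=\|w_a\|_1\le18/\tau$. We may assume that $\omega>0$. Weight each vertex sequence by the expected number of selected candidates that follow it. This measure has total mass $|\Omega|\omega/t$, and it is at most $\Delta|\Omega|$ times the stationary law. After normalization, Lemma~\ref{lem:entropy} applies with $K=\Delta t/\omega$ and $\varrho_v=w_{a,v}/\omega$. Since $nB\le R^{r+8}$ and $\ln(e\theta)\le\theta$ for $\theta>0$,
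\[
\sum_v\cE(\sqrt{w_{a,v}})\le\frac{3\omega}t\Big(\ln(nB)+\ln\frac e{\omega t}\Big)\le\frac{3\omega(r+8)}\tau+\frac3{t^2}=O(r/\tau^2).
\]

(4) We generate the process lazily. To \emph{expose} a new slot, draw for each $s<t$ a $\mathrm{Poisson}(\Delta)$ number of lifted walks that have this slot in position $s$. By reversibility, such a walk is obtained by walking from the slot in both directions. Keep the admissible walks that contain no previously exposed slot, and give them ranks. Candidates through previously exposed slots are already known. A Poisson process is independent on disjoint sets, so this reveals the candidates through the slot with the correct joint law.

One exposure takes at most $t^2\Delta$ zone tests in expectation. One oracle call needs at most $t$ exposures. We make at most $(t\Delta)^2$ calls for each candidate through the given slot, or for the added candidate.
\end{proof}

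\subsection{From Packings to Labels}\label{sec:label}

Let $b_a=1/(1+\tau_aw_a)$. For a set $\cI$ of indices, define a labeling $\pi^{\cI}$ as follows. A vertex $y$ goes through the indices $a\in\cI$ in order. At index $a$ it stops with label $(a,v)$ with probability $\tau_aw_{a,v}(y)b_a(y)$, and it \emph{passes} with the remaining probability $b_a(y)$. If it passes every index, its label is $*$. We write $\pi$ for the labeling that uses all indices.

\begin{lemma}\label{lem:smooth}
We have $\cE(\sqrt{\pi^{\cI}})\le O(r)\sum_{a\in\cI}1/\tau_a$. In particular, $\delta(\pi)=O(\sqrt{r/L})$.
\end{lemma}

\begin{proof}
The square root of the outcome distribution at index $a$ is the normalization of the vector $\big(1,(\sqrt{\tau_aw_{a,v}(y)})_v\big)$. Normalization is $1$-Lipschitz on vectors of length at least $1$. So this square root has energy $O(r/\tau_a)$, by Lemma~\ref{lem:packing}(3). The label is a function of independent outcomes, one for each index. Squared Hellinger distance is subadditive over products and does not increase under maps, which proves the first claim. The second follows from~\eqref{eq:delta} and $\sum_a1/\tau_a\le2/L$.
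\end{proof}

We use $L$ time scales for each $j$ so that one of the packings is sparse on the vertices that pass the earlier ones.

\begin{lemma}\label{lem:pigeon}
Let $\chi_{(j,i)}=\prod_{i'<i}b_{(j,i')}$. For every $j\in[r-1]$, some index $a=(j,i)$ satisfies $\tau_a\ip{w_a}{\chi_a}\le19/\sqrt L$.
\end{lemma}

\begin{proof}
The sum $\sum_i\chi_{(j,i)}(1-b_{(j,i)})$ telescopes and is at most $1$. So some $a=(j,i)$ has $\ip{\chi_a}{1-b_a}\le1/L$. Put $g=\tau_aw_a$. Then $1-b_a=g/(1+g)$ and $\|g\|_2\le18$. By Cauchy--Schwarz,
\[
\ip{g}{\chi_a}^2\le\ip{\chi_a}{1-b_a}\,\ip{g}{1+g}\le342/L.\qedhere
\]
\end{proof}

Draw $(u,u')$ and then $Z\sim\pi_u$. Let $\bar\pi$ be the law of $Z$, and let $\nu_Z$ be the law of $(u,u')$ given $Z$.

\begin{lemma}\label{lem:sample}
We can draw $Z\sim\bar\pi$, followed by $R^{11}$ independent edges from $\nu_Z$, using in expectation $\sqrt MR^{O(1)}$ queries and $R^{O(1)}$ samples from $\mu$.
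\end{lemma}

\begin{proof}
To simulate the outcome of a vertex $y$ at index $a$, repeat the following until it produces an outcome. With probability $1/(1+\tau_a)$, pass. Otherwise examine a uniform slot of $y$ in a fresh packing, and stop with label $(a,v)$ if a selected candidate from $v$ covers it. The probabilities of passing and of stopping with $(a,v)$ are in the required ratio $1:\tau_aw_{a,v}(y)$. The expected number of repetitions is at most $1+\tau_a$. We can therefore sample from $\pi_y$ and from $\bar\pi$, and we can toss coins of bias $b_a(y)$.

It remains to sample $u$ given $Z$, since $u'$ is then a uniform neighbor of $u$. For $Z=*$, draw vertices from $\mu$ until one receives the label $*$. This takes $1/\bar\pi(*)$ attempts in expectation.

For $Z=(a,v)$, an attempt runs a lifted walk from $v$. If the walk is admissible, add it with a uniform rank to a fresh process. If it is then selected, let $y$ be its vertex in a uniform position, and output $y$ with probability $\prod_{a'\le a}b_{a'}(y)$. In all other cases the attempt fails. In expectation, candidates from $v$ cover $|\Omega|\mu(y)w_{a,v}(y)$ slots of $y$. So the Mecke formula shows that an attempt outputs $y$ with probability
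\[
\frac{|\Omega|\mu(y)w_{a,v}(y)}{\Delta|\Omega|\mu(v)\,t_a}\prod_{a'\le a}b_{a'}(y)=\frac{\mu(y)\pi_y(Z)}{\tau_at_a\Delta\,\mu(v)} .
\]
A successful attempt thus has the correct law, and the expected number of attempts is $\tau_at_a\Delta\mu(v)/\bar\pi(Z)$. Averaged over $Z\sim\bar\pi$, the number of attempts per edge is at most $1+\sum_a\tau_at_a\Delta=R^{O(1)}$. Lemma~\ref{lem:packing}(4) bounds the expected cost of each attempt.
\end{proof}

\subsection{A Spectral Filter}\label{sec:filter}

Fix an index $a=(j,i)$ and one packing for it, and write $\tau$, $t$ and $W$ as before. Consider the polynomial
\[
q(\lambda)=\sum_{m=k}^{2k}\binom{2k}m\lambda^{\tau m}(1-\lambda^\tau)^{2k-m}=\sum_{\ell=t}^{2t}c_\ell\lambda^\ell .
\]
Its coefficients satisfy $\sum_\ell|c_\ell|\le9^k\le R^3$. Since $\tau$ is even, for $\lambda\in[-1,1]$ we have $q(\lambda)=\Pr[\mathrm{Bin}(2k,\lambda^\tau)\ge k]\in[0,1]$. Markov's inequality for the number of failures gives
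\begin{equation}\label{eq:q}
1-q(\lambda)\le2(1-\lambda^\tau)\le2\tau(1+\lambda).
\end{equation}
Let $D$ be multiplication by $\sqrt{1-W}$, and define $A=D\,q(DPD)\,D$. This operator nearly fixes a function that changes sign across edges and has little weight on the packing.

\begin{lemma}\label{lem:filter}
Every function $f$ satisfies $\|f-Af\|_2^2\le4\tau\ip{f}{(I+P)f}+9\tau\ip{W}{f^2}$.
\end{lemma}

\begin{proof}
The operator $DPD$ is self-adjoint with spectrum in $[-1,1]$, so $0\preceq A\preceq I$. By~\eqref{eq:q},
\[
\|f-Af\|_2^2\le\ip{f}{(I-A)f}\le\ip{W}{f^2}+2\tau\ip{Df}{(I+DPD)Df}.
\]
The last inner product equals $\ip{W(1-W)}{f^2}+\ip{f-Wf}{(I+P)(f-Wf)}$. Since $0\preceq I+P\preceq2I$, the second summand is at most $2\ip{f}{(I+P)f}+4\ip{W^2}{f^2}$. The lemma follows from $W(1-W)+4W^2\le4W$.
\end{proof}

Next we discard the confined walks from $A$. Let $F(X_0,\dots,X_\ell)=\prod_{s=0}^\ell(1-W(X_s))$, and let $F'=F\cdot\one_{X\text{ not confined}}$. By reversibility,
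\[
Af=\sum_zd(z)f(z)\sum_\ell c_\ell\,p_\ell^F(z,\cdot).
\]
Define the \emph{features} $\varphi_{a,z}$ and the operator $A'$ by
\[
\varphi_{a,z}=\sum_\ell c_\ell\,p_\ell^{F'}(z,\cdot),\qquad A'f=\sum_zd(z)f(z)\varphi_{a,z}.
\]

\begin{lemma}\label{lem:confined}
Let $(f_Z)$ be a family of functions that does not depend on the packing and satisfies $\sum_Zf_Z^2\le1$ pointwise. Then $\E\sum_Z\|(A-A')f_Z\|_2^2\le5/R$.
\end{lemma}

\begin{proof}
We have $A-A'=\sum_\ell c_\ell K_\ell$, where $K_\ell f(y)=\E[(F-F')(X)f(X_0)\mid X_\ell=y]$ for a stationary walk $X$ of length $\ell$. Jensen's inequality and Lemma~\ref{lem:packing}(1) give
\[
\E\sum_Z\|K_\ell f_Z\|_2^2\le\E[(F-F')(X)]\le5/\Delta .
\]
By the triangle inequality, the quantity in the lemma is at most $(\sum_\ell|c_\ell|)^2\cdot5/\Delta\le5/R$.
\end{proof}

The features are spread out, because a walk that is not confined must visit a vertex outside its zone. Precisely, reversibility and~\eqref{eq:zone} give, for $\ell\ge t$,
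\[
p_\ell^{F'}(z,y)\le\sum_{s<t}\ \sum_{y'\notin N_a(z)}p_s(z,y')P^{\ell-s}(y,y')\le2tR^{-j}\le R^{1-j}.
\]

To toss a coin of bias $F'$, test whether the walk is confined, and check whether an independent uniform slot in each position is uncovered. Define $\hat\varphi_{a,z}$ by replacing each $p_\ell^{F'}(z,y)$ with its estimate from Lemma~\ref{lem:paths}, clipped to $[0,R^{1-j}]$. By Lemma~\ref{lem:packing}(4), one value of $\hat\varphi_{a,z}$ costs $\sqrt MR^{O(1)}$ expected queries.

Both $|\varphi_{a,z}|$ and $|\hat\varphi_{a,z}-\varphi_{a,z}|$ are at most $R^{4-j}$ everywhere. Since $\sum_yd(y)p_\ell(z,y)=1$ and $\sum_yd(y)\le M$, their sums weighted by degree are at most $R^3$ and $2R^{-7}$ respectively. Hence
\begin{equation}\label{eq:features}
\sum_yd(y)\varphi_{a,z}(y)^2\le R^{7-j},\qquad\sum_yd(y)\big(\hat\varphi_{a,z}(y)-\varphi_{a,z}(y)\big)^2\le2R^{-3-j}.
\end{equation}

\subsection{A Small Subspace for Each Label}\label{sec:landmarks}

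For $0\le j\le r-2$, let $\cZ_j$ be the set of labels $(a,v)$ whose index $a$ has first coordinate $j+1$. Let $\cZ_{r-1}=\{*\}$. For $Z=(a,v)$, let $\sigma_Z$ be the law of the endpoint of a walk from $v$ whose length is uniform in $\{0,\dots,t_a-1\}$. Thus $\sigma_Z(z)=d(z)\bar p_{a,v}(z)/t_a$. Let $\sigma_*=\mu$. From~\eqref{eq:zone} and $2|E|\le R^r$ we get, for every $\cI$,
\begin{equation}\label{eq:sigma}
\sigma_Z(z)\ge d(z)R^{-j-2}\qquad\text{whenever }Z\in\cZ_j\text{ and }\pi^{\cI}_z(Z)>0 .
\end{equation}

\begin{definition}\label{def:space}
Draw one packing for each index, and use it to define the features of that index. For $Z\in\cZ_j$, draw $R^{10}$ independent \emph{landmarks} from $\sigma_Z$. If $j\ge1$, let $\cH_Z$ be the span of the functions $\hat\varphi_{(j,i),z}$, over all $i\in[L]$ and all landmarks $z$. If $j=0$, let $\cH_Z$ be the span of the indicator functions of the landmarks.
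\end{definition}

These spaces have dimension at most $LR^{10}$, and their construction does not refer to any cut.

\begin{lemma}\label{lem:span}
Let $x$ be a cut with $\Pr[x(u)=x(u')]\le\eps$. There are functions $h_Z\in\cH_Z$, determined by $x$ and the random choices in Definition~\ref{def:space}, such that
\[
\Pr[\sgn h_Z(u)\ne x(u)]=O(r/\sqrt L).
\]
The probability is over those choices and an independent pair $u\sim\mu$, $Z\sim\pi_u$.
\end{lemma}

\begin{proof}
First fix $j\in[r-1]$, and take $a=(j,i)$ from Lemma~\ref{lem:pigeon}. Let $\cI$ consist of the indices $(j,i')$ with $i'<i$, together with all indices whose first coordinate is $j+1$. For $Z\in\cZ_j$, put
\[
f_Z(y)=x(y)\sqrt{\pi_y^{\cI}(Z)} .
\]
Omitting indices only removes factors $b_{a'}\le1$ from the probability of such a label. Therefore
\[
\pi_y(Z)\le f_Z(y)^2\qquad\text{and}\qquad\sum_{Z\in\cZ_j}f_Z^2\le\chi_a\le1 .
\]
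The numbers $\tau_{a'}$ with $a'\in\cI$ are distinct powers of $L$, each at least $L\tau_a$. Treating cut and uncut edges separately, we get from Lemma~\ref{lem:smooth} that
\[
\sum_{Z\in\cZ_j}\ip{f_Z}{(I+P)f_Z}=\frac12\,\E\sum_{Z\in\cZ_j}\big(f_Z(u)+f_Z(u')\big)^2\le\cE(\sqrt{\pi^{\cI}})+2\eps=O\Big(\frac r{L\tau_a}\Big).
\]
The functions $f_Z$ do not depend on the packing that defines $A$ and $A'$ for the index $a$. Lemmas~\ref{lem:filter}, \ref{lem:pigeon} and~\ref{lem:confined} now give
\begin{equation}\label{eq:approx}
\E\sum_{Z\in\cZ_j}\|f_Z-A'f_Z\|_2^2=O\big(r/L+1/\sqrt L+1/R\big)=O(1/\sqrt L).
\end{equation}

We approximate $A'f_Z$ by importance sampling. Put $\alpha(z)=d(z)f_Z(z)/\sigma_Z(z)$, and let $h_Z\in\cH_Z$ be the average of $\alpha(z)\hat\varphi_{a,z}$ over the landmarks. If functions $g_z$ satisfy $\sum_yd(y)g_z(y)^2\le\theta$ for all $z$, then~\eqref{eq:sigma} implies
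\[
\E_{z\sim\sigma_Z}\|\alpha(z)g_z\|_2^2\le\theta R^{j+2}\|f_Z\|_2^2 .
\]
Apply this to the two bounds in~\eqref{eq:features}. The average of $\alpha(z)\varphi_{a,z}$ over the $R^{10}$ landmarks has mean $A'f_Z$, and its expected squared distance from that mean is at most $\|f_Z\|_2^2/R$. By convexity, its expected squared distance from $h_Z$ is at most $2\|f_Z\|_2^2/R$. Together with~\eqref{eq:approx}, this yields
\begin{equation}\label{eq:approx2}
\E\sum_{Z\in\cZ_j}\|f_Z-h_Z\|_2^2=O(1/\sqrt L).
\end{equation}

For $j=0$, take $f_Z(y)=x(y)\sqrt{\pi_y(Z)}$, and use $\one_z/d(z)$ in place of both $\varphi_{a,z}$ and $\hat\varphi_{a,z}$. Then $A'$ is the identity and~\eqref{eq:features} holds, so the same sampling argument proves~\eqref{eq:approx2}.

Finally, if $\sgn h_Z(y)\ne x(y)$, then $\pi_y(Z)\le f_Z(y)^2\le(f_Z(y)-h_Z(y))^2$. Summing~\eqref{eq:approx2} over the $r$ values of $j$ completes the proof.
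\end{proof}

\subsection{Concluding the Proof}\label{sec:conclude}

\begin{algo}[$\textsc{TolerantTest}(G,M,r,\rho)$]\label{alg:tolerant}
Perform $L$ trials of the following steps. The trials share the zones and are otherwise independent. Accept if and only if the average score is at most $\rho/2$.
\begin{enumerate}
\item Draw $Z\sim\bar\pi$ and $R^{11}$ edges from $\nu_Z$, using Lemma~\ref{lem:sample}.
\item Construct $\cH_Z$ with fresh randomness, and evaluate its spanning functions at the ends of these edges.
\item Let the \emph{score} be the minimum, over $h\in\cH_Z$, of the fraction of the sampled edges that $\sgn h$ leaves uncut.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Given $Z$, the sampled edges are independent of $\cH_Z$. By~\eqref{eq:vc}, the expected score is within $o(1)$ of
\[
\Psi=\E\min_{h\in\cH_Z}\ \Pr_{(u,u')\sim\nu_Z}[\sgn h(u)=\sgn h(u')].
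\]

Suppose that $\dist(G)\ge\rho$. Apply Lemma~\ref{lem:patch} with $U=[n]$, taking $x_Z$ to be an optimal cut for $\nu_Z$. Together with Lemma~\ref{lem:smooth}, this gives
\[
\Psi\ge\rho-\delta(\pi)\ge\rho-O(\sqrt{r/L})\ge4\rho/5 .
\]

Suppose that $\dist(G)\le\eps$. Take an optimal cut $x$ and the functions $h_Z$ of Lemma~\ref{lem:span}. An edge left uncut by $\sgn h_Z$ is either uncut by $x$, or has an end at which the two cuts differ. The lemma bounds the probability that they differ at $u$. The same bound holds at $u'$ up to an additive $\delta(\pi)$, which is the cost of replacing $\pi_u$ by $\pi_{u'}$. Hence
\[
\Psi\le\eps+O(r/\sqrt L)+\delta(\pi)\le\rho/5 .
\]

Scores lie in $[0,1]$, and $L\ge C/\rho^2$. By Chebyshev's inequality, the algorithm is correct with probability at least $0.95$.

Step 1 uses, in expectation, $\sqrt MR^{O(1)}$ queries and $R^{O(1)}$ samples. Step 2 computes $R^{O(1)}$ feature values, at an expected cost of $\sqrt MR^{O(1)}$ queries each. Step 3 makes no queries. Stop the algorithm if the number of queries or of samples exceeds $100$ times its expected bound. This loses at most $0.02$ in success probability, and inaccurate estimates lose $o(1)$. Since $R=M^{1/r}$, the theorem follows.
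\end{proof}

\appendix
\section{Some Auxiliary Lemmas}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:patch}]
Draw an infinite sequence of independent pairs $(Z_m,\theta_m)$, where $Z_m$ is a uniform label and $\theta_m$ is uniform in $[0,1]$. Each vertex $v$ adopts the first $Z_m$ with $\theta_m<\pi_v(Z_m)$. The adopted label $Z(v)$ has law $\pi_v$. Two vertices $v,w$ stop at different pairs with probability
\[
\frac{\sum_Z|\pi_v(Z)-\pi_w(Z)|}{\sum_Z\max\{\pi_v(Z),\pi_w(Z)\}}\le\sum_Z|\pi_v(Z)-\pi_w(Z)| .
\]
Put $x(v)=x_{Z(v)}(v)$. If $x(u)=x(u')$, then either $Z(u)\ne Z(u')$ or $x_{Z(u)}(u)=x_{Z(u)}(u')$. Taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Append one step $X_t\sim P(X_{t-1},\cdot)$, which preserves the hypothesis. Given $X_0=v$, the law of $X$ is at most $K/\Pr[X_0=v]$ times the stationary law. Its relative entropy from the stationary law, averaged over $v$, is therefore at most $\ln(nK)$.

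Let $J$ be the law of $(X_0,X_S,X_{S+1})$. Let $\varrho'_v(y)=\Pr[X_0=v,\,X_{S+1}=y]/\mu(y)$, and let $Q(w,y)=\mu(w)P(w,y)$, which is symmetric. Define three distributions on triples $(v,w,y)$ by
\[
J_1=\varrho_v(w)Q(w,y),\qquad J_2=\varrho'_v(y)Q(w,y),\qquad J_3=\varrho_v(y)Q(w,y).
\]
The chain rule and the convexity of relative entropy give
\[
\ln(nK)\ge\sum_{s<t}\E\,\KL\big(\mathrm{law}(X_{s+1}\mid X_0,\dots,X_s)\,\big\|\,P(X_s,\cdot)\big)\ge t\,\KL(J\|J_1).
\]
The stationary walk is reversible, so we may also expand from the last vertex:
\[
\ln(nK)\ge\sum_{s<t}\E\,\KL\big(\mathrm{law}(X_s\mid X_0,X_{s+1},\dots,X_t)\,\big\|\,P(X_{s+1},\cdot)\big)\ge t\,\KL(J\|J_2).
\]
Shifting $S$ by one shows that $\sum|J_2-J_3|\le2/t$. For distributions $p$ and $p'$, the sum $\sum(\sqrt p-\sqrt{p'})^2$ is at most $\KL(p\|p')$ and at most $\sum|p-p'|$. The triangle inequality along $J_1,J,J_2,J_3$ now yields
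\[
2\sum_v\cE(\sqrt{\varrho_v})=\sum\big(\sqrt{J_1}-\sqrt{J_3}\big)^2\le\frac{3(2\ln(nK)+2)}t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
For $\ell=0$ it suffices to average coin tosses, so let $\ell\ge1$. Write $p=p_\ell(z,y)$, $p^+=p+1/M$ and $\xi=R^{-10}$.

Set $m_0=\one_z$. For $s<\ell$, call $v$ \emph{heavy at time $s$} if $m_s(v)>d(v)/\sqrt M$, and let $m_{s+1}$ be the sum of $m_s(v)P(v,\cdot)$ over these heavy vertices. No vertex is heavy at time $\ell$. Thus $m_s(v)$ is the probability that a walk from $z$ is at $v$ at time $s$ and was at a heavy vertex at every earlier time. The vertices that are heavy at any one time have total degree at most $\sqrt M$. So $O(\ell\sqrt M)$ queries determine all the functions $m_s$, along with all the walks they count.

Let $\Theta=\ell/\sqrt M+m_\ell(y)/d(y)$, and note that $\Theta\le R\sqrt M\,p^+$. An \emph{attempt} runs a walk $Y_\ell=y,Y_{\ell-1},\dots,Y_0$ from $y$. It picks each time $s$ at which $Y_s$ is not heavy with probability $m_s(Y_s)/(d(Y_s)\Theta)$, and it fails with the remaining probability. These probabilities sum to at most $1$, by the choice of $\Theta$. It then draws one of the walks counted by $m_s(Y_s)$, in proportion to its probability, and appends $Y_{s+1},\dots,Y_\ell$.

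A walk $\gamma$ from $z$ to $y$ can arise only from the first time $s$ at which it is not heavy. By reversibility, it is produced with probability
\[
\frac1{d(\gamma_s)\Theta}\prod_{i<s}P(\gamma_i,\gamma_{i+1})\prod_{s\le i<\ell}P(\gamma_{i+1},\gamma_i)=\frac1{d(y)\Theta}\prod_{i<\ell}P(\gamma_i,\gamma_{i+1}).
\]
So an attempt succeeds with probability $p/\Theta$, and it then returns a walk from $z$ conditioned to end at $y$.

Make $N=\lceil\sqrt MR^{35}\rceil$ attempts, so that $Np^+/\Theta\ge R^{34}$. Let $\hat p$ be $\Theta$ times the fraction of successes. Toss the coin on each of the first $R^{22}$ successful walks, and output $\hat p$ times the average outcome. If there are fewer successes, output $0$.

The following bounds fail with probability $e^{-\Omega(R^2)}$, by Chernoff's inequality. First, $|\hat p-p|\le\xi p^+/8$. Second, if $p\ge\xi p^+/4$, then there are enough successes, and the average outcome is within $\xi/4$ of $p_\ell^F(z,y)/p$. In that case the error is at most $\xi p^+$. If instead $p<\xi p^+/4$, then both the output and $p_\ell^F(z,y)$ lie in $[0,\xi p^+]$.
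\end{proof}

\begin{lemma}[Sparsification]\label{lem:sparse}
Fix $\alpha\in(0,1/2)$. Given $\hat m\in[|E|/3,|E|]$, we can simulate access to a random graph $G'$ that has the following properties with probability $1-o(1)$ as $n\to\infty$.
\begin{enumerate}
\item[(1)] $|\dist(G')-\dist(G)|\le\alpha+o(1)$, and $2|E(G')|\le24\alpha^{-1}n\ln^2n$.
\item[(2)] A query to $G'$ costs $O(\log^2n)$ queries to $G$.
\item[(3)] A sample from the stationary distribution of $G'$ costs, in expectation, $O(1)$ samples from $\mu$ and $O(\log^2n)$ queries to $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta=\alpha\hat m/n$ and $\lambda=\ln^2n$. The vertex set of $G'$ consists of $c(v)=\lfloor d(v)/\theta\rfloor$ copies of each vertex $v$, so its size is $n'\le2|E|/\theta\le6n/\alpha$. Let $G_0$ be obtained from $G$ by deleting the vertices with $c(v)=0$. This deletes at most $n\theta\le\alpha|E|$ edges, so $|\dist(G_0)-\dist(G)|\le\alpha$. Each edge of $G_0$ gives rise to a $\mathrm{Poisson}(\lambda/\theta)$ number of edges of $G'$, each joining independent uniform copies of its two ends.

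The expected number of edges of $G'$ is $m'=\lambda|E(G_0)|/\theta\ge\lambda n'/4$. Fix a cut of $G'$. Its number of uncut edges is Poisson. The mean is $m'$ times the expected uncut fraction in $G_0$ when every vertex takes the sign of a random copy. The minimum of this mean over all cuts is therefore $m'\dist(G_0)$. Poisson tail bounds and a union bound over the $2^{n'}$ cuts show that, with probability $1-o(1)$, we have $|E(G')|=(1+o(1))m'$ and $\dist(G')=\dist(G_0)+o(1)$. Each degree in $G'$ is Poisson with mean at most $\lambda d(v)/(\theta c(v))\le2\lambda$, so all degrees are at most $4\lambda$ with probability $1-o(1)$. This proves (1).

To expose a copy of $v$, draw a $\mathrm{Poisson}(\lambda d(v)/(\theta c(v)))$ number of proposals. Each proposal is a uniform neighbor of $v$ in $G$ together with a uniform copy of that neighbor. Discard it if the neighbor has no copies, or if the chosen copy has already been exposed. Edges to exposed copies are already known, so this reveals the neighborhood with the correct law. We list it in sorted order. With probability $1-o(1)$, no copy has more than $4\lambda$ proposals, which proves (2).

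For (3), draw $v\sim\mu$, keep it with probability $\theta c(v)/d(v)$, and choose a uniform copy. Each copy is obtained with probability $\theta/(2|E|)$. Accept it with probability equal to its degree in $G'$ divided by $4\lambda$. An accepted copy has the stationary law of $G'$, and the acceptance probability is $\theta|E(G')|/(4\lambda|E|)=\Omega(1)$.
\end{proof}

\end{document}
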